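\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{BigTheorem}{Theorem}
\renewcommand{\theBigTheorem}{\Alph{BigTheorem}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\se}{\mathsf{e}}

\begin{document}

\title[Divisibility of modular $L$-values]{Divisibility of modular $L$-values in abelian extensions with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theorems of Washington and Friedman control the power of a prime $\ell$ dividing the Dirichlet $L$-values $L(0,\chi)$ as $\chi$ varies over the characters unramified outside a finite set $S$. We prove that for any newform of weight two, any $S$, and every $\ell\notin S$, the nonzero twisted central values have bounded $\ell$-adic valuation. The bound is uniform in $\ell$, and shows that only $O(x/(\log x)^{2-\epsilon})$ primes up to $x$ divide any of these values.
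\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Statement of the main result}\label{intro}

Let $f=\sum a_ne^{2\pi inz}$ be a normalized newform of weight two on $\Gamma_1(N)$, with coefficient field $K_f$. For $r\in\Q$ put $\{r\}=2\pi i\int_{i\infty}^rf(z)\,dz$. By \cite{manin,shimura} we may fix periods $\Omega^\pm$ such that the modular symbols
\[
[r]^\pm=\frac{\{r\}\pm\{-r\}}{2\Omega^\pm}
\]
are integers of $K_f$. For a primitive Dirichlet character $\chi$ of conductor $q>1$ and sign $\chi(-1)=\pm1$, the algebraic part of the twisted central value is the algebraic integer
\[
\cL(\chi)=\frac{\tau(\bar\chi)L(f,\chi,1)}{\Omega^\pm}
=\sum_{a\bmod q}\bar\chi(a)[a/q]^\pm .
\]

Fix a nonempty finite set of primes $S$, and let $\mathcal X_S$ be the set of such $\chi$ whose conductor has all its prime factors in $S$. Rohrlich \cite{rohrlich} proved that $\cL(\chi)\ne0$ for all but finitely many $\chi\in\mathcal X_S$. Our concern is with the prime factors of these numbers. For a prime $\ell\notin S$ define
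\[
t_\ell=\prod_{p\in S}p^{\mathrm{ord}_p(\ell^{w}-1)},
\qquad w=2\prod_{p\in S}(p-1),
\]
and let $v_\ell$ be any extension of $\mathrm{ord}_\ell$ to $\bar\Q$. The main result, proved in \S\ref{galois}, is the following.

\begin{BigTheorem}\label{A}
There is a constant $C$, depending only on $f$, its periods, and $S$, such that
\[
v_\ell(\cL(\chi))\le C\,\frac{t_\ell\log t_\ell}{\log\ell}
\]
for every prime $\ell\notin S$ and every $\chi\in\mathcal X_S$ with $\cL(\chi)\neq0$.
\end{BigTheorem}

There is no hypothesis on $N$ or on the residual representation at $\ell$, and the primes of $S$ may divide the conductor in any proportions. The dependence on $\ell$ gives the first part of the next statement. Set $t_0=4\prod_{p\in S}p(p-1)$.

\begin{BigTheorem}\label{B}\
\begin{enumerate}
\item For every $\epsilon>0$, the number of primes $\ell\le x$ which divide the norm of at least one nonzero $\cL(\chi)$, $\chi\in\mathcal X_S$, is $O(x/(\log x)^{2-\epsilon})$.
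\item For all but finitely many $\ell$, and every $\chi\in\mathcal X_S$ with $\cL(\chi)\ne0$, a proportion $\gg1/t_\ell$ of the characters $\chi'=\chi^{1+t_0j}$, $j\in\Z$, satisfy $v_\ell(\cL(\chi'))=0$.
\end{enumerate}
\end{BigTheorem}

For Dirichlet $L$-values, nonvanishing modulo $\ell$ is due to Washington \cite{washington} when $S$ has one element and to Friedman \cite{friedman} in general. Horie \cite{horie} proved a density theorem for class numbers in the spirit of Theorem \ref{B}(a). Vatsal \cite{vatsal} and Cornut \cite{cornut} treated anticyclotomic twists of cusp forms by means of Ratner's theorems. For cyclotomic twists of cusp forms, nonvanishing modulo $\ell$ goes back to Ash and Stevens \cite{AS} if the ramification is unrestricted, and was studied in towers by Kim and Sun \cite{KS}. The closest work is \cite{cusp}, which treats $S=\{p\}$ under a conjecture on the distribution of tuples of cusps, and is unconditional for $p=2,3$. I know of no bound in the literature that is independent of $\chi$ when $S$ contains a prime $p\ge5$.

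One expects more than Theorem \ref{A}, namely that $v_\ell(\cL(\chi))=0$ for almost all $\chi$ at \emph{every} non-Eisenstein prime, once the periods are suitably normalized. That is not proved here.

The proof begins as Washington's does. A Galois average turns the divisibility of $\cL(\chi)$ into a congruence, valid for every $a$, among the modular symbols at the points $\eta a/q$, where $\eta$ runs over the roots of unity in $\prod_{p\in S}\Z_p$. Modular symbols have size $O(\log q)$, and this alone gives $v_\ell(\cL(\chi))\ll_\ell\log\log q$. To remove the dependence on $q$ we cut the geodesic from $i\infty$ to $\eta a/q$ into three pieces. The two outer pieces vary slowly with $\eta a/q$ and with $(\eta a)^{-1}/q$ respectively, where the inverse is taken modulo $q$. The estimate of \S\ref{multilinear} shows that they cannot conspire. The short middle pieces are jointly equidistributed by \S\ref{horocycles}. Modulo a large ideal the sum of the middle pieces then has a greater bias than the sum of the outer pieces, so the two sums cannot cancel.

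The one deep input is the effective Ratner theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW} for two factors. We deduce from it what we need for several factors; a general theorem of that kind is sketched in \cite{LMY}. Pairs of discrete horocycles were studied in \cite{BM,assing}. The induction in \S\ref{multilinear} is a variant of the PET induction of Bergelson \cite{bergelson} and Leibman \cite{leibman}.

\subsection{Notation and conventions}\label{notation}

We write $e(x)=e^{2\pi ix}$, and $\E$ denotes an average or expectation. Let
\[
G=\SL_2(\R),\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
\se=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
Put $\Z_S=\prod_{p\in S}\Z_p$. Let $\mu$ be the torsion subgroup of $\Z_S^\times$, and let $\eta_1=1,\eta_2,\dots,\eta_d$ represent $\mu/\{\pm1\}$.

Throughout \S\S\ref{horocycles}--\ref{symbols} the integer $q=\prod_{p\in S}p^{n_p}$ tends to infinity along a sequence on which $n_p\gg\log q$ for every $p\in S$. Other conductors are reduced to this case in \S\ref{valuations}. Anything not called fixed may depend on $q$. A quantity is \emph{negligible} if it is $O(q^{-\kappa})$, where $\kappa>0$ and the implied constant depend only on the sequence and on the fixed data. For $b\in\Z_S$ we regard $b/q$ as an element of $\Q/\Z$. A \emph{progression} is a residue class in $\Z_S^\times$ modulo a divisor $m=q^{o(1)}$ of $q$ which is divisible by every $p\in S$.

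We let $\Gamma=\Gamma_1(M)$ with $4\le M=q^{o(1)}$, and give $X=\Gamma\backslash G$ its invariant probability measure. Fix a left invariant Riemannian metric on $G$. For a function $\Phi$ on $G$ or $X$, let $\|\Phi\|$ be the sum of its supremum norm and its Lipschitz constant. Right translation by $g$ multiplies this by $O(\|g\|^2)$. Write $[x,y]=\Gamma u_xa_y$, so that $[x,y]u_s=[x+sy,y]$.

A function $\phi$ on $G$ is \emph{automorphic} if $\phi(\gamma g)=\nu(\gamma)\phi(g)$ for a unitary character $\nu$ of $\Gamma$ with $\nu(u_1)=1$. We then set
\[
c_\phi(s)=\int_X\phi(gu_s)\overline{\phi(g)}\,dg.
\]

\section{Horocycles}\label{horocycles}

\subsection{Mixing and moments}

Selberg's bound $\lambda_1\ge3/16$ and the decay of matrix coefficients give an absolute constant $0<c<1$ such that
\begin{equation}\label{mixing}
\int_X\Phi(xu_t)\Psi(x)\,dx\ll|t|^{-c}\|\Phi\|\,\|\Psi\|
\end{equation}
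whenever $\Phi$ has mean zero, uniformly in $M$. The next lemma is a case of \cite{BEG}. We include the argument to show that it is uniform in $M$.

\begin{Lem}\label{multiple}
For each $k$ there is $c_k>0$ such that, if $\|\Phi_i\|\le1$ and $|t_i-t_j|\ge T\ge1$ for $i\ne j$, then
\[
\int_X\prod_{i=1}^k\Phi_i(xu_{t_i})\,dx=\prod_{i=1}^k\int_X\Phi_i+O_k(T^{-c_k}).
\]
\end{Lem}

\begin{proof}
By induction we may assume that $k\ge2$, that $0=t_1<\dots<t_k$, and that $\Phi_k$ has mean zero. Let $1\le L\le T$. Replace $x$ by $xa_{1+s}$ and average over $0\le s\le L/t_k$. As $a_{1+s}u_t=u_{t+st}a_{1+s}$, the integral is
\[
\int_X\Phi_1(x)\,\E_s\prod_{i\ge2}\Phi_i(xu_{t_i+st_i})\,dx+O(L/T).
\]
Apply the Cauchy--Schwarz inequality, and then the inductive hypothesis to the functions $\Phi_i(xu_{st_i})\overline{\Phi_i(xu_{s't_i})}$, which have norm $O(L^2)$. The square of the displayed integral is at most
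\[
\E_{s,s'}|c_{\Phi_k}((s-s')t_k)|+O(L^{2k}T^{-c_{k-1}})
\]
in absolute value. The first term is $O(L^{-c})$. Take $L$ to be a small power of $T$.
\end{proof}

For $T\ge M$ there is a partition of unity $\alpha_0,\dots,\alpha_J$ on $X$ such that $J$ and all $\|\alpha_j\|$ are $T^{O(1)}$, the integral of $\alpha_0$ is at most $1/T$, and the support of $\alpha_j$ has diameter at most $T^{-5}$ for $j\ge1$. To construct it, cover the preimage of a large compact subset of $\SL_2(\Z)\backslash G$ by small balls, choose bump functions $\rho_j$ equal to $1$ on them, and put $\alpha_j=\rho_j\prod_{i<j}(1-\rho_i)$. The \emph{cell} of a point $\xi$ is the random index equal to $j$ with probability $\alpha_j(\xi)$. When several points are given, their cells are chosen independently.

\begin{Lem}\label{moments}
Fix $k$. Let $\mathcal T$ be a set of $T$ integers, and let $\Delta=-\Delta$ be a set of boundedly many integers, containing $0$. Let $W_t$, $t\in\mathcal T$, be random variables bounded by $1$. Suppose that
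\[
\E\,W_{t_1}\cdots W_{t_k}\overline{W_{t_{k+1}}\cdots W_{t_{2k}}}\ll T^{-k}
\]
whenever there is a $j$ with $t_j-t_l\notin\Delta$ for all $l\ne j$. Then for any set $\mathcal V$ of at most $T^{k-1}$ sequences bounded by $1$,
\[
\E\max_{v\in\mathcal V}\big|\E_{t\in\mathcal T}\,v_tW_t\big|\ll T^{-1/2k}.
\]
\end{Lem}

\begin{proof}
A graph on $2k$ vertices with no isolated vertex has at most $k$ components, so only $O(T^k)$ tuples fail to have such a $j$. Thus $\E|\E_tv_tW_t|^{2k}\ll T^{-k}$ for each $v$. Sum over $v$ and use H\"older's inequality.
\end{proof}

\subsection{Parallel horocycles}

The following is \cite[Theorem 1.1]{LMW} for $Y=(\SL_2(\Z)\backslash G)^2$, on which $G$ acts diagonally.

\begin{Thm}[Lindenstrauss--Mohammadi--Wang]\label{lmw}
There are $A,\kappa>0$ and a Sobolev norm $\mathcal S$ with the following property. Let $x_0\in Y$, let $R$ be large in terms of the injectivity radius at $x_0$, and let $T\ge R^A$. Then either
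\[
\int_0^1\varphi(x_0u_ra_{1/T})\,dr-\int_Y\varphi\ll\mathcal S(\varphi)R^{-\kappa}
\qquad\text{for all }\varphi\in C_c^\infty(Y),
\]
or $x_0$ is within $R^A(\log T)^AT^{-1}$ of a periodic $G$-orbit of volume at most $R$.
\end{Thm}

In this subsection $\delta>0$ is fixed, $R\ge q^\delta$, and $q^{-1}\le y\le q^{-1/2}$. Define
\[
\cB(R,y)=\{\beta\in\R/\Z: |r\beta-r'|\le Ry\text{ for some integers }r,r'\text{ with }1\le r\le R\}.
\]

\begin{Lem}\label{pair}
Let $\beta\notin\cB(R,y)$. If $\Phi,\Psi$ are functions on $X$ of norm at most $1$, and $\Phi$ has mean zero, then $\int_0^1\Phi([x,y])\Psi([x+\beta,y])\,dx$ is negligible.
\end{Lem}

\begin{proof}
Apply Theorem \ref{lmw} to the point $x_0=(1,u_\beta)$, which lies in a fixed compact set, with $T=1/y$ and with a small power $R_0$ of $q$ in place of $R$. A periodic orbit of volume at most $R_0$ is the orbit of $(1,D^{-1/2}\gamma)$ for a primitive integral matrix $\gamma$ of determinant $D\ll R_0$. If it passes within a small distance $\rho$ of $x_0$, we may choose $\gamma$ with $D^{-1/2}\gamma=u_\beta+O(\rho)$. The second column $(r',r)$ of $\gamma$ then satisfies $1\le r\ll D^{1/2}$ and $|r\beta-r'|\ll D^{1/2}\rho$. For $R_0$ small enough this contradicts the hypothesis on $\beta$.

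So the first alternative holds. Truncating and smoothing at the scale of a small power of $q$, we find that the curve is equidistributed in $Y$ with negligible error against all functions of norm at most $1$.

We now pass to $X^2$. The curve is invariant under $u_s$, so $\Phi\otimes\Psi$ may be replaced by its average $F$ over $u_s$, $0\le s\le L$. By \eqref{mixing}, $\int|F|\ll L^{-c/2}$. The sum of $|F|$ over the fibres of $X^2\to Y$ dominates $|F|$, has norm $O(M^4L^2)$, and has mean $O(M^4L^{-c/2})$. Take $L$ to be a small power of $q$.
\end{proof}

Taking $\Psi=1$, $\beta=\sqrt2$ and $R=q^{1/5}$ shows that a single horocycle is equidistributed with negligible error. The next proof composes Markov operators, in the manner of Ryzhikov's work on pairwise independent joinings \cite{ryzhikov}. No condition is placed on the differences $\beta_i-\beta_j$.

\begin{Prop}\label{isolated}
Fix $K\ge1$, and let $\beta_1,\dots,\beta_K\notin\cB(R,y)$. If $\Phi,\Psi_1,\dots,\Psi_K$ are functions on $X$ of norm at most $1$, and $\Phi$ has mean zero, then
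\[
I=\int_0^1\Phi([x,y])\prod_{j=1}^K\Psi_j([x+\beta_j,y])\,dx
\]
is negligible.
\end{Prop}

\begin{proof}
We use induction on $K$, starting from Lemma \ref{pair}, and may assume that the functions are real. Let the integer $T$ be a small power of $q$, and put $\mathcal T=\{T,2T,\dots,T^2\}$. Choose $x$ uniformly. Let $b$ be the cell of $[x,y]$, let $i$ be the tuple of cells of the points $[x+\beta_l,y]$ with $l<K$, and let $j$ be the cell of $[x+\beta_K,y]$. Write $P$ for their joint law, and put
\[
m_b=\int\alpha_b,\qquad p_i=P(i),\qquad r_j=P(j).
\]
The inductive hypothesis gives $P(b,i)=m_bp_i+O(T^{O(1)}q^{-\kappa})$, and likewise for $P(b,j)$.

Discard every index which involves the cell $0$, or whose mass $m_b$, $p_i$ or $r_j$ is below $T^{-1}(J+1)^{-K}$. This loses probability $O(1/T)$. If $T$ is a small enough power of $q$, the remaining indices satisfy
\[
P(b,i)\le2m_bp_i,\qquad P(b,j)\le2m_br_j.
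\]
Define $N_b:\ell^2(p)\to\ell^2(r)$ by
\[
(N_bv)(j)=\sum_i\frac{P(b,i,j)}{m_br_j}v(i).
\]
Both $N_b$ and its adjoint have nonnegative entries and row sums at most $2$.

For $t\in\mathcal T$, translating all the functions by $u_t$ does not change $I$. Each translate is constant on a cell up to $O(1/T)$. Let $\varphi_t(b)$, $v_t(i)$ and $w_t(j)$ be values of the translates of $\Phi$, $\prod_{l<K}\Psi_l$ and $\Psi_K$ on the indicated cells. Then
\[
I=\langle A_tv_t,w_t\rangle+O(1/T),\qquad A_t=\sum_bm_b\varphi_t(b)N_b.
\]
For a fixed integer $n\ge1$ the spectral theorem gives
\[
|\langle A_tv_t,w_t\rangle|^{2n}\le\langle(A_t^*A_t)^nv_t,v_t\rangle.
\]
The expression $\langle N_{b_1}^*N_{b_2}\cdots N_{b_{2n-1}}^*N_{b_{2n}}v_t,v_t\rangle$ is a linear combination of the products $v_t(i)v_t(i')$. Its coefficients are nonnegative, do not depend on $t$, and have sum at most $4^n$. Expanding and averaging over $t$, we obtain
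\[
|I|^{2n}\ll\E\max_{i,i'}\big|\E_{t\in\mathcal T}\,v_t(i)v_t(i')W_t\big|+1/T,
\qquad W_t=\prod_{l=1}^{2n}\Phi(z_lu_t),
\]
where $z_1,\dots,z_{2n}$ are independent and uniform on $X$.

Fix $k$, depending only on $K$, such that there are at most $T^{k-1}$ pairs $(i,i')$. If some element occurs exactly once among $t_1,\dots,t_{2k}$, then Lemma \ref{multiple} gives
\[
\E\prod_jW_{t_j}=\Big(\int_X\prod_j\Phi(zu_{t_j})\,dz\Big)^{2n}\ll T^{-2nc'}
\]
with $c'>0$ depending only on $k$. Choose $n$ with $2nc'\ge k$, and apply Lemma \ref{moments} with $\Delta=\{0\}$.
\end{proof}

The following consequence uses a device of Venkatesh \cite{venkatesh}. It is uniform in the characters of the automorphic functions.

\begin{Cor}\label{fourier}
Fix $K\ge0$, and let $\beta_1,\dots,\beta_K\notin\cB(R,y)$. Let $\phi_0,\dots,\phi_K$ be automorphic functions of norm at most $1$, with $c_{\phi_0}(s)\ll|s|^{-c}$. Then the Fourier coefficients of
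\[
\Theta(x)=\phi_0(u_xa_y)\prod_{j=1}^K\phi_j(u_{x+\beta_j}a_y)
\]
are uniformly negligible.
\end{Cor}

\begin{proof}
Shift $x$ by $sy$, average over $0\le s\le L$, and apply Cauchy--Schwarz. The square of the absolute value of any Fourier coefficient is at most
\[
\E_{s,s'}\Big|\int_0^1\Theta(x+sy)\overline{\Theta(x+s'y)}\,dx\Big|.
\]
The functions $\phi_j(gu_s)\overline{\phi_j(gu_{s'})}$ are $\Gamma$-invariant and have norm $O(L^2)$. By Proposition \ref{isolated} the last expression is at most $\E_{s,s'}|c_{\phi_0}(s-s')|+O(L^{2K+2}q^{-\kappa})$. Take $L$ to be a small power of $q$.
\end{proof}

\subsection{Multiplication by roots of unity}

Let $\cO\subset\Z_S$ be the product over $p\in S$ of the rings generated by the roots of unity of $\Z_p$. The \emph{size} of an element of $\cO$ is the largest absolute value of a complex conjugate of one of its components. The group $\cO/\Z$ is torsion free, and $\mu\cap\Z=\{\pm1\}$. Taking norms gives the following.

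\begin{Lem}\label{liouville}
Suppose that $b\in\cO$ has size at most $Y$, where $Y\ge1$, and is divisible in $\Z_S$ by an integer whose $p$-part exceeds $Y^p$ for every $p\in S$. Then $b=0$.
\end{Lem}

\begin{Prop}\label{joint}
There is a fixed $0<\kappa_0\le1/2$ such that, for any progression $\cC$ and any functions $\Psi_i$ on $X$,
\[
\E_{a\in\cC}\prod_{i=1}^d\Psi_i([\eta_ia/q,1/q])
=\prod_{i=1}^d\int_X\Psi_i+O\Big(q^{-\kappa_0}\prod_{i=1}^d\|\Psi_i\|\Big).
\]
\end{Prop}

\begin{proof}
Let $m$ be the modulus of $\cC$. By Lemma \ref{liouville} we may fix $\delta>0$ such that
\begin{equation}\label{dioph}
b/q\notin\cB(q^\delta,1/q)\qquad\text{for all }b\in\cO\setminus\Z\text{ of size }O(q^\delta).
\end{equation}
Consider more generally a product of a fixed number of factors
\[
\Psi([(\eta_ia+b)/q,1/q]),
\]
each with its own function $\Psi$ of norm at most $1$, its own \emph{type} $i\le n$, and its own \emph{shift} $b\in\cO$ of size $O(q^\delta)$. Suppose that one factor of type $1$, with shift $b_0$, has mean zero, and that $b-b_0\notin\Z$ for every other factor of type $1$. We prove by induction on $n$ that the average of the product over $\cC$ is negligible. This suffices, as any type can play the role of type $1$.

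If $n=1$, then by \eqref{dioph} we are averaging a function $\Theta$ as in Corollary \ref{fourier} over a coset of $(m/q)\Z$. Its Lipschitz constant is $O(q)$, so it is within $O(L^{-1}\log L)$ of its Fej\'er mean of order $qL$. Only $O(mL)$ Fourier coefficients of the latter contribute to the average. Take $L$ to be a small power of $q$.

Let $n>1$, and let $T$ be a small power of $q$. Replace $a$ by $a+mt\eta_n^{-1}$ and average over $1\le t\le T$. The points of type $n$ are translated by $u_{mt}$. By the case already proved, none of them has cell $0$, except with probability $O(1/T)$. Their cells then determine the product of the factors of type $n$, as a sequence in $t$, up to $O(1/T)$. This allows at most $T^{k-1}$ sequences, for some fixed $k$.

Let $W_t$ be the product of the other factors. Let $\Delta$ consist of the integers $\pm t$ such that $b-b_0+mt\eta_1/\eta_n\in\Z$ for some shift $b$ of type $1$, including $b_0$. Each $b$ gives at most one $t$, since $\eta_1/\eta_n\notin\Z$. If $t_j-t_l\notin\Delta$ for all $l\ne j$, the inductive hypothesis applies to the product of the $W_{t_l}$ and their conjugates, with the distinguished factor taken from $W_{t_j}$. The resulting exponent does not depend on $T$. So Lemma \ref{moments} applies once $T$ is a small enough power of $q$.
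\end{proof}

\section{A multilinear estimate}\label{multilinear}

\subsection{Statement and parameters}

This section is devoted to the proof of the following.

\begin{Prop}\label{outer}
Fix $\epsilon>0$ and $K\ge1$, and let $q^\epsilon\le H\le q^{1/4}$. Let $\phi_0,\dots,\phi_K$ be automorphic functions of norm at most $1$, with $|c_{\phi_0}(s)|\le1/|s|$, and put
\[
\psi_j(b)=\phi_j(u_{b/q}a_{H/q})\qquad(b\in\Z_S).
\]
Let $P_0z=z$. For $j\ge1$ let $P_jz$ be either $\eta z$ for some $\eta\in\mu\setminus\{\pm1\}$, or $\lambda/z$ for some $\lambda\in\Z_S^\times$. Then $\E_{z\in\cC}\prod_j\psi_j(P_jz)$ is negligible for every progression $\cC$.
\end{Prop}

Fix $\delta>0$, small in terms of $\epsilon$, $S$ and the sequence of moduli. Put $R=\lceil q^\delta\rceil$, and let $W$ be the product over $p\in S$ of the least power of $p$ exceeding $R^{11}$. Define $\sigma$ by $q^\sigma=H/(WR^2)$, and set
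\[
Q=\prod_{p\in S}p^{\lfloor\sigma n_p\rfloor},\qquad q'=q/(QW).
\]
Then $\epsilon/2\le\sigma\le1/4$ and $Q\asymp H/(WR^2)$. For each $p\in S$, the $p$-part of $Q$ exceeds a fixed power of $q$ which does not depend on $\delta$. Hence $W\mid Q\mid q'$, and the modulus of $\cC$ divides $Q$. For integers $|h|\le R$ we have
\begin{equation}\label{slow}
\psi_j(b+Qh)=\psi_j(b)+O(1/R).
\end{equation}
Let $\cB$ be the set of $b\in\Z_S$ with $b/q\in\cB(R,H/q)$.

\subsection{Directions}

Regard the $P_j$ as elements of $\mathrm{GL}_2(\Z_S)$. Let $\mathcal K$ be the kernel of reduction modulo $Q$ on $\SL_2(\Z_S)$. It acts on $\Z_S^\times$ by fractional linear maps, preserving the Haar probability measure and the set $\cC$.

The \emph{direction} of $P\in\mathrm{GL}_2(\Z_S)$ is $D(P)=P^{-1}\se P$. The \emph{flow} of a direction $D$ is the family $T^h=1+QhD\in\mathcal K$, $h\in\Z$. If $D(P)\equiv D\pmod q$ then
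\begin{equation}\label{translate}
PT^hz\equiv Pz+Qh\pmod q.
\end{equation}
A direction is \emph{near} if it is congruent to $\se$ modulo $q'$, and \emph{far} otherwise. We have $D(P_j)\not\equiv\se\pmod Q$ for $j\ge1$.

\begin{Lem}\label{transverse}
Let $D$ be a far direction which is congruent modulo $Q$ to some $D(P_j)$, and let $T$ be its flow. The set of $z\in\Z_S^\times$ such that $T^hz-z\in\cB-\cB$ for some $1\le h\le R$ has measure $O(1/R)$.
\end{Lem}

\begin{proof}
Write $D=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&-\alpha\end{smallmatrix}\right)$, so that
\[
T^hz-z=\frac{Qh(\beta+2\alpha z-\gamma z^2)}{1+Qh(\gamma z-\alpha)}.
\]
If this lies in $\cB-\cB$, then its product with some $1\le r\le R^2$ is congruent modulo $q$ to an integer of absolute value at most $2R^2H$. That integer is $Qr'$ for some $r'=O(R^4W)$, and
\begin{equation}\label{congruence}
rh(\beta+2\alpha z-\gamma z^2)\equiv r'\big(1+Qh(\gamma z-\alpha)\big)\pmod{q/Q}.
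\end{equation}
Note that $R^4W=R^{O(1)}$, with exponent depending only on $S$. Reduce \eqref{congruence} modulo $Q$.

If $P_jz=\eta z$ we get $rh\equiv r'\eta$, which contradicts Lemma \ref{liouville}. If $P_jz=\lambda/z$ we get $rhz^2\equiv-r'\lambda$. As $r,h,r'$ vary this confines $z$ to a set of measure $R^{O(1)}/Q\ll1/R$.

If $j=0$ we get $r'=rh$, and \eqref{congruence} says that $q/Q$ divides $rhF(z)$, where
\[
F(z)=(\beta-1+Qh\alpha)+(2\alpha-Qh\gamma)z-\gamma z^2.
\]
As $D$ is far, there is a $p\in S$ for which the least valuation $n$ of $\alpha,\beta-1,\gamma$ is less than $\mathrm{ord}_p(q')$. Some coefficient of $F$ has valuation at most $n+1$. After dividing $F$ by its content, we have a primitive polynomial over $\Z_p$, of degree at most two, whose value at $z$ is divisible by a power of $p$ that is $\gg R^{11}/R^3$. This has probability $O(R^{-4})$. Sum over the $R^3$ pairs $(r,h)$.
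\end{proof}

\subsection{Elimination}

An \emph{item} is a pair $(\psi,P)$ with $\psi\in\{\psi_j,\bar\psi_j\}$ and $P\in P_j\mathcal K$ for some $j$. Its direction is $D(P)$. A near item has $j=0$, and so $P\in\mathcal K$. A \emph{system} is a list of items beginning with $(\psi_0,1)$, and its \emph{mean} is
\[
\E_{z\in\Z_S^\times}\prod\psi(Pz).
\]
A system is \emph{admissible} if, for every near item after the first, the set of $z$ with $Pz-z\in\cB$ has measure at most $R^{-1/2}$. The system of the $(\psi_j,P_j)$ is admissible.

Let $D$ be the direction of a far item, with flow $T$. A \emph{step along $D$} with parameter $h$ deletes all items whose direction is congruent to $D$ modulo $q$. It then appends $(\bar\psi,PT^h)$ for each remaining item $(\psi,P)$.

\begin{Lem}\label{step}
Take an admissible system of bounded length with mean $I$, and let $D$ be the direction of one of its far items. Some step along $D$ gives an admissible system whose mean $I'$ satisfies
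\[
|I|^2\ll|I'|+R^{-1/2}.
\]
The same holds if the indicator function of $\cC$ is inserted in $I$.
\end{Lem}

\begin{proof}
Replace $z$ by $T^hz$ and average over $0\le h<R$. By \eqref{slow} and \eqref{translate} the deleted factors change by $O(1/R)$, and the indicator of $\cC$ does not change. If $I_h$ is the mean after the step with parameter $h$, Cauchy--Schwarz gives
\[
|I|^2\ll R^{-1}\sum_{|h|<R}|I_h|+R^{-2}.
\]
It remains to show that only $O(R^{1/2})$ values of $h$ give inadmissible systems.

Let $(\psi,P)$ be a remaining item for which $D(PT^h)$ is near for some $h$. Then $P\in\mathcal K$. The direction $\tilde D=PDP^{-1}$ is congruent to $D$ modulo $Q$. It is far, because
\[
\tilde D-\se=(PT^h)\big(D-D(PT^h)\big)(PT^h)^{-1}.
\]
Its flow satisfies $PT^h=\tilde T^hP$ for all $h$.

For a given $z$, consider the set of $|h|<R$ with $\tilde T^hPz-z\in\cB$. Every element $h$, with at most two exceptions, is followed by another within distance $R$. For such $h$ the point $\tilde T^hPz$ lies in the set of Lemma \ref{transverse}. Since $\tilde T^hP$ preserves the measure,
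\[
\sum_{|h|<R}\mathrm{meas}\{z:PT^hz-z\in\cB\}\ll1.
\]
So only $O(R^{1/2})$ terms exceed $R^{-1/2}$.
\end{proof}

\begin{Lem}\label{termination}
Starting from a system of bounded length, one can remove all far items in a bounded number of steps, whatever parameters are used.
\end{Lem}

\begin{proof}
For $i\in\Z$ let $m_i$ be the greatest common divisor of $q$ and the numerator of $q'Q^i$. Then $m_i\mid m_{i+1}\mid Qm_i$. Also $m_0=q'$ and $m_2=q$, while $m_i=1$ for some fixed negative $i$. A \emph{class of level $i$} is a congruence class of directions modulo $m_i$.

Since $D$ commutes with its flow $T$,
\[
D(PT^h)-D=T^{-h}(D(P)-D)T^h.
\]
Suppose that $D$ lies in a class $\mathcal D$ of level $i$. If $D(P)\notin\mathcal D$, the identity shows that $D(PT^h)\notin\mathcal D$. If $D(P)\in\mathcal D$, it shows that $D(PT^h)\equiv D(P)\pmod{Qm_i}$. In particular a step along a direction in $\mathcal D$ never creates an item in an empty subclass of $\mathcal D$ of level $i+1$.

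We claim that a class of level $i\le2$ consisting of far directions can be emptied by steps along its own directions, and that the number of steps is bounded in terms of $i$ and the length of the system. For $i=2$ one step suffices. For $i<2$, use descending induction to empty the occupied subclasses of level $i+1$ one after another. They remain empty by the preceding paragraph, and each step at most doubles the length. This proves the claim.

Now suppose that all items lie in the class of $\se$ of level $i<0$. This holds at the start, with $m_i=1$. Its subclasses of level $i+1$ other than that of $\se$ consist of far directions. Empty them one after another. Then all items lie in the class of $\se$ of level $i+1$. Continue until $i=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{outer}]
By Lemmas \ref{step} and \ref{termination} it suffices to show that an admissible system of bounded length, all of whose items are near, has negligible mean. The indicator of $\cC$, a set of measure $q^{-o(1)}$, disappears in the first step.

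Let $(\psi,P)$ be a near item, and let $(\gamma,\rho)$ be the bottom row of $P$. The top row of $D(P)$ is $(\gamma\rho,\rho^2)$, so $\rho^2\equiv1$ and $\gamma\equiv0$ modulo $q'$. For $z\equiv z'\pmod{QW}$ it follows that
\[
Pz-Pz'=\frac{z-z'}{(\gamma z+\rho)(\gamma z'+\rho)}\equiv z-z'\pmod q.
\]
Thus, on each residue class modulo $QW$, every $P$ is a translation modulo $q$. Outside a proportion $O(R^{-1/2})$ of the classes, no item after the first translates by an element of $\cB$.

On such a class the average is a Riemann sum of mesh $QW/q$ for a function $\Theta$ as in Corollary \ref{fourier}, with $y=H/q$. It differs from the integral of $\Theta$ by $O(QW/H)=O(R^{-2})$, and the integral is negligible.
\end{proof}

\section{Sums of modular symbols}\label{symbols}

\subsection{Small harmonic forms}

By a \emph{harmonic form} of level $M$ we mean $\omega=\mathrm{Re}(h(z)\,dz)$ with $h\in S_2(\Gamma_1(M))$. Let $\|\omega\|_\infty$ and $\|\omega\|_2$ be the norms of its pointwise hyperbolic length, the second taken with respect to the probability measure. The mean value inequality and the Fourier expansions at the cusps give the standard bound
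\begin{equation}\label{sup}
\|\omega\|_\infty\le M^{O(1)}\|\omega\|_2.
\end{equation}
Define
\[
F_\omega(z)=e\Big(\int_z^{i\infty}\omega\Big),\qquad
\phi_\omega(g)=F_\omega(gi),\qquad
C_\omega(t)=\int_X\phi_\omega(ga_{e^t})\overline{\phi_\omega(g)}\,dg.
\]
The function $\phi_\omega$ is automorphic, and has norm $O(1+\|\omega\|_\infty)$.

\begin{Lem}\label{spectral}
There are absolute constants $\theta_0,\gamma_0>0$ with the following property. Suppose that $\|\omega\|_\infty\le\theta_0$, and put $\theta=\|\omega\|_2$. Then $C_\omega$ is real, and for $t$ larger than an absolute constant,
\[
e^{-80\theta^2t}-2e^{-t/3}\le C_\omega(t)\le e^{-\gamma_0\theta^2t}.
\]
If moreover $\omega$ has integral periods, then $\omega=0$.
\end{Lem}

\begin{proof}
Consider the Laplacian on functions on the upper half plane which transform like $F_\omega$. Let $v$ be smooth and compactly supported on the modular curve, with mean $v_0$. As $\omega$ is orthogonal to $dv$,
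\[
\|d(F_\omega v)\|_2=\|dv-2\pi iv\omega\|_2
\ge\big(\|dv\|_2^2+4\pi^2|v_0|^2\theta^2\big)^{1/2}-2\pi\theta_0\|v-v_0\|_2.
\]
Selberg's bound gives $\|v-v_0\|_2\ll\|dv\|_2$. So the right side is $\gg\theta\|v\|_2$ for small $\theta_0$, and the bottom of the spectrum is $\gg\theta^2$. If the periods are integral then the constant function has eigenvalue $0$, and hence $\theta=0$.

Let $\rho$ be the spectral measure of $F_\omega$. It is a probability measure with mean $\|dF_\omega\|_2^2=4\pi^2\theta^2$. We have $C_\omega(t)=\int\varphi_\lambda(t)\,d\rho(\lambda)$, where
\[
\varphi_{s(1-s)}(t)=\frac1{2\pi}\int_0^{2\pi}(\cosh t+\sinh t\cos\alpha)^{-s}\,d\alpha
\]
is the spherical function. For large $t$ and $\lambda\ge1/4$ we have $|\varphi_\lambda(t)|\le\varphi_{1/4}(t)\le e^{-t/3}$. For $\lambda=s(1-s)$ with $0\le s\le1/2$ we have $\lambda\le s\le2\lambda$, and
\[
e^{-st}\le\varphi_\lambda(t)\le\varphi_{1/4}(t)^{2s}.
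\]
Here the first inequality holds pointwise in the integral, and the second is Jensen's. The upper bound for $C_\omega$ follows. In all cases $\varphi_\lambda(t)\ge e^{-2\lambda t}-2e^{-t/3}$, so Jensen's inequality for $\rho$ gives the lower bound.
\end{proof}

\subsection{Smoothing}

For a smooth automorphic function $\phi$, a function $k\in C_c^\infty(\R)$ and $\tau>0$, define the automorphic function
\[
\phi[k,\tau](g)=\int k(s)\phi(gu_sa_{1/\tau})\,ds.
\]
Then
\begin{equation}\label{smoothing}
\phi[k,\tau](u_xa_{\tau y})=\int k(s)\phi(u_{x+s\tau y}a_y)\,ds.
\end{equation}
Applying $\tau\,d/d\tau$ to \eqref{smoothing} has the effect of replacing $k$ by $-(sk)'$.

\begin{Lem}\label{smooth}
If $\|\phi\|\ll1$, then $\|\phi[k,\tau]\|\ll_k1+1/\tau$ and $c_{\phi[k',\tau]}(s)\ll_k1/|s|$.
\end{Lem}

\begin{proof}
Let $\mathsf h=\mathrm{diag}(\frac12,-\frac12)$, and let $\mathsf f$ be the transpose of $\se$. View these matrices as left invariant derivations, and omit $\tau$ from the notation. Using $u_{-s}\mathsf fu_s=\mathsf f-2s\mathsf h-s^2\se$ and integrating by parts, we find
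\begin{align*}
\se(\phi[k])&=-\phi[k'],\\
\mathsf h(\phi[k])&=(\mathsf h\phi)[k]-\phi[(sk)'],\\
\mathsf f(\phi[k])&=\tau^{-1}(\mathsf f\phi)[k]-2(\mathsf h\phi)[sk]+\phi[(s^2k)'].
\end{align*}
This proves the first bound.

Put $b(s)=\int_X\phi[k](gu_s)\overline{\phi[k'](g)}\,dg$, so that $b'=-c_{\phi[k']}$. Since $u_{\lambda s}=a_\lambda u_sa_\lambda^{-1}$, replacing $s$ by $\lambda s$ is the same as translating both functions by $a_\lambda^{-1}$. Their $\mathsf h$-derivatives are bounded, so differentiation at $\lambda=1$ gives $sb'(s)\ll1$.
\end{proof}

\subsection{Nonconstancy modulo one}

\begin{Thm}\label{nonconstant}
Let $\omega_1,\dots,\omega_d$ be harmonic forms of level $M_0=q^{o(1)}$ such that
\[
\max_i\|\omega_i\|_\infty\to0,\qquad\theta:=\max_i\|\omega_i\|_2=q^{-o(1)}.
\]
Let $\cC$ be a progression. For $q$ large, the function
\[
a\longmapsto\sum_{i=1}^d\int_{\eta_ia/q}^{i\infty}\omega_i
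\]
is not constant modulo $\Z$ on $\cC$.
\end{Thm}

\begin{proof}
Suppose that it is constant along a subsequence. Let $N'$ be the part of $M_0$ prime to $q$. Shrink $\cC$ so that its modulus is divisible by $M_0/N'$, and take $M=M_0^2$. With $\kappa_0$ as in Proposition \ref{joint}, fix $\epsilon>0$ such that
\begin{equation}\label{epsilon}
\epsilon\le\frac{\kappa_0}{4d},\qquad240\,d\epsilon\le\frac{\gamma_0\kappa_0}{16}.
\end{equation}
Put $H_0=q^\epsilon$ and $y=H_0/q$.

We first cut the geodesics. Let $b$ be an integer in $\eta_i\cC$, and let $N'bb'\equiv1\pmod q$. Choose
\[
\gamma=\begin{pmatrix}b&*\\q&N'b'\end{pmatrix}\in\SL_2(\Z),
\]
and let $\omega_i^\vee$ be the pullback of $\omega_i$ by $z\mapsto\gamma(N'z)$. The bottom row of $\gamma$ modulo $M_0$ does not depend on $b$ or $b'$, so neither does $\omega_i^\vee$. Replacing $b'$ by $b'+q$ shows that $\omega_i^\vee$ is invariant under $u_1$. It is also invariant under $\Gamma(M_0N')$. It is therefore a harmonic form of level $M$, with the same supremum norm as $\omega_i$.

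The map $z\mapsto\gamma(N'z)$ sends $i\infty$ to $b/q$, and sends $-b'/q+iy$ to $b/q+i/(qN'H_0)$. Hence
\[
F_{\omega_i}(b/q+iy)\,F_{-\omega_i^\vee}(-b'/q+iy)
=e\Big(\int_{b/q}^{i\infty}\omega_i\Big)\Psi_i([b/q,1/q]),
\]
where $\Psi_i(g)=\phi_{\omega_i}(ga_{H_0})\overline{\phi_{\omega_i}(ga_{1/(N'H_0)})}$. The function $\Psi_i$ is $\Gamma$-invariant and has norm $O(q^{2\epsilon})$. Its mean is $C_{\omega_i}(t)$, where $t=\log(N'H_0^2)$ lies between $2\epsilon\log q$ and $3\epsilon\log q$.

List the $2d$ functions $\phi_{\omega_i}$ and $\phi_{-\omega_i^\vee}$ as $\phi_j$. List the corresponding maps $a\mapsto\eta_ia$ and $a\mapsto-1/(N'\eta_ia)$ as $P_j$. Set
\[
J_0=\E_{a\in\cC}\prod_{j=1}^{2d}\phi_j(u_{P_j(a)/q}a_y),
\qquad Z=q^{-\gamma_0\kappa_0\theta^2/16}.
\]
By the assumed constancy, $|J_0|=|\E_a\prod_i\Psi_i([\eta_ia/q,1/q])|$. Proposition \ref{joint}, the lower bound in Lemma \ref{spectral}, and \eqref{epsilon} give
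\begin{equation}\label{lower}
|J_0|\ge Z-\text{negligible}.
\end{equation}

Next we show that smoothing barely changes $J_0$. Fix a smooth compactly supported probability density $k$, and define
\[
J(\tau)=\E_{a\in\cC}\prod_{j=1}^{2d}\phi_j[k,\tau](u_{P_j(a)/q}a_{\tau y}).
\]
Put $T=q^{\kappa_0/4}$, and let $1\le V\le q^{\epsilon/2}$. By \eqref{smoothing}, $J(1/V)=J_0+O(1/V)$.

For $1/V\le\tau\le T$, the derivative $\tau J'(\tau)$ is a sum of $2d$ averages. In the $j$th of them, $k$ is replaced by $-(sk)'$ in the $j$th factor. Take $z=P_j(a)$ as the variable. It runs over a progression, and every other map becomes $\eta z$ with $\eta\ne\pm1$, or $\lambda/z$. Also $q^{\epsilon/2}\le\tau H_0\le q^{1/4}$. So Lemma \ref{smooth} and Proposition \ref{outer} give $\tau J'(\tau)\ll V^{2d}q^{-\kappa}$, with $\kappa$ independent of $V$. Taking $V$ to be a small power of $q$ and integrating,
\begin{equation}\label{stable}
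J(T)=J_0+\text{negligible}.
\end{equation}

Finally we bound $J(T)$. Choose $\omega=\omega_i$ with $\|\omega\|_2=\theta$, and bound all the other factors by $1$. Apply Proposition \ref{joint} to the single function $g\mapsto|\phi_\omega[k,T](ga_{TH_0})|^2$, which has norm $O(TH_0)$. Up to a negligible error,
\[
|J(T)|^2\le\int_X|\phi_\omega[k,T]|^2
=\iint k(s)k(s')\,C_\omega\big(2\,\mathrm{arcsinh}(T|s-s'|/2)\big)\,ds\,ds'.
\]
The argument of $C_\omega$ is at least $\log T$ unless $|s-s'|<T^{-1/2}$. The upper bound in Lemma \ref{spectral} therefore gives
\[
|J(T)|\le T^{-\gamma_0\theta^2/2}+\text{negligible}=Z^2+\text{negligible}.
\]

With \eqref{lower} and \eqref{stable}, this shows that $Z(1-Z)$ is negligible. But $Z=q^{-o(1)}$ because $\theta\to0$, and $1-Z\gg\theta^2=q^{-o(1)}$. This is a contradiction.
\end{proof}

\section{Valuations of twisted $L$-values}\label{valuations}

We return to the notation of \S\ref{intro}. The conductor $q$ of $\chi\in\mathcal X_S$ is now arbitrary, and implied constants depend only on $f$, its periods, and $S$.

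By the Manin--Drinfeld theorem, $[\,\cdot\,]^\pm$ comes from a linear map $H_1(X_1(N),\Q)\to K_f$. Hence each complex conjugate of the function $r\mapsto[r]^\pm$ is the integral from $r$ to $i\infty$ of a fixed complex linear combination of harmonic forms of level $N$. By Manin's continued fraction algorithm \cite{manin}, each conjugate of $[a/q]^\pm$ is $O(\log q)$.

\subsection{The ideal of short sums}

Let $t$ be a positive multiple of $t_0$, and put
\[
E=K_f(\mu_t),\qquad g=[E:\Q],\qquad U=\{u\in(\Z/q\Z)^\times:u^t=1\}.
\]
Then $g\ll t$ and $|U|\le2t^{|S|}$. Let $\mathfrak a(\chi,t)$ be the ideal of $\cO_E$ generated by the sums
\[
\Sigma(a)=\sum_{u\in U}\bar\chi(u)[ua/q]^\pm,\qquad a\in(\Z/q\Z)^\times.
\]

\begin{Prop}\label{ideal}
There is a constant $C_1$ such that $\mathrm N\mathfrak a(\chi,t)\le t^{C_1g}$ for every $t$ and every $\chi\in\mathcal X_S$ with $\cL(\chi)\ne0$.
\end{Prop}

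\begin{proof}
Since $|U|\cL(\chi)=\sum_a\bar\chi(a)\Sigma(a)$, the ideal $\mathfrak a=\mathfrak a(\chi,t)$ is nonzero. Put $B=(\mathrm N\mathfrak a)^{1/g}$. Then $B\ll|U|\log q$.

If the proposition fails, there is a sequence along which $\log B/\log t\to\infty$. Along it
\[
B\to\infty,\qquad t=B^{o(1)},\qquad B\le(\log q)^{1+o(1)}.
\]
So $q\to\infty$ and $t=(\log q)^{o(1)}$, and consequently $\mathrm N\mathfrak a=B^g=q^{o(1)}$.

Pass to a subsequence on which $\mathrm{ord}_p(q)/\log q$ converges for each $p\in S$, and let $S_1$ be the nonempty set of primes where the limit is positive. Write $q=q_0q_1$, where $q_1$ is the $S_1$-part of $q$, so that $q_0=q^{o(1)}$. We shall apply Theorem \ref{nonconstant} to $S_1$ and $q_1$, and the symbols $\mu,\eta_i$ now refer to $S_1$.

Decompose $\chi=\chi_0\chi_1$ and $U=U_0\times U_1$ accordingly, and write $a/q=a_0/q_0+a_1/q_1$. Let $t_1$ be the $S_1$-part of $t$. For large $q$ we have $4t_1^2\le q_1$, $t_1^2\mid q_1$, and
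\[
U_1=\mu\times\{1+bq_1/t_1:b\bmod t_1\}.
\]
As $\chi_1$ is primitive, $\chi_1(1+bq_1/t_1)=e(a_*b/t_1)$ for some unit $a_*$ modulo $t_1$. As the Gauss sum of $\bar\chi_0$ is nonzero, we may fix a unit $a_0$ with
\[
G_0:=\sum_{u\in U_0}\bar\chi_0(u)e(ua_0/q_0)\ne0.
\]
The terms of $\Sigma(a)$ indexed by $u$ and $-u$ are equal. So for $a_1\equiv a_*\pmod{t_1}$ we have $\Sigma(a)=\sum_i\sigma_i(\eta_ia_1/q_1)$, where
\[
\sigma_i(r)=2\bar\chi_1(\eta_i)\sum_{u\in U_0}\ \sum_{b\bmod t_1}
\bar\chi_0(u)\,e(-a_*b/t_1)
\Big[r+\frac{ua_0}{q_0}+\frac{\eta_ia_*b}{t_1}\Big]^\pm.
\]

The function $\sigma_i$ is obtained by integrating a complex combination of harmonic forms of level $M_0=N(q_0t_1)^2=q^{o(1)}$. For $i=1$, the first Fourier coefficient of its holomorphic part is a nonzero multiple of $t_1G_0$. This combination is thus nonzero, and has a nonzero period. Therefore $\sigma_1(r_0)\ne0$ for some $r_0\in\Q$.

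The root discriminant of $E$ is $O(t)$. By Minkowski's theorem there is a nonzero $\vartheta\in\mathfrak a^{-1}$ all of whose conjugates are $O(t^{1/2}/B)$. The products of elements of $\mu_t$ with a fixed integral basis of $K_f$ span $E$. After multiplying $\vartheta$ by one of them, we may assume that $\mathrm{Tr}_{E/\Q}(\vartheta\sigma_1(r_0))\ne0$.

There are harmonic forms $\omega_i$ of level $M_0$ with
\[
\mathrm{Tr}_{E/\Q}(\vartheta\sigma_i(r))=\int_r^{i\infty}\omega_i,
\qquad\|\omega_i\|_\infty\ll g|U|t^{1/2}/B\to0.
\]
The form $\mathrm N\mathfrak a\cdot\omega_1$ is nonzero and has integral periods. By the last assertion of Lemma \ref{spectral}, $\|\omega_1\|_\infty>\theta_0/\mathrm N\mathfrak a$. So $\|\omega_1\|_2=q^{-o(1)}$ by \eqref{sup}, and Theorem \ref{nonconstant} applies. But for all $a_1\equiv a_*\pmod{t_1}$,
\[
\sum_i\int_{\eta_ia_1/q_1}^{i\infty}\omega_i=\mathrm{Tr}_{E/\Q}(\vartheta\Sigma(a))\in\Z.
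\]
This is a contradiction.
\end{proof}

\subsection{Galois conjugation}\label{galois}

The group $U^\perp$ of characters modulo $q$ trivial on $U$ consists of the $t$th powers. Its component at $p$ is a cyclic $p$-group, generated by the $t$th power of the component of $\chi$, since $\chi$ is primitive and $t_0\mid t$. Thus $U^\perp$ is generated by $\chi^t$, and all prime factors of its order lie in $S$.

The group $U$ contains $-1$ and the kernel of reduction modulo $q/p$ for each $p\mid q$. So every member of
\[
\chi U^\perp=\{\chi^{1+tj}:j\in\Z\}
\]
is primitive and has the same sign as $\chi$. By orthogonality,
\begin{equation}\label{trace}
\sum_{\chi'\in\chi U^\perp}\chi'(a)\cL(\chi')=|U^\perp|\,\Sigma(a).
\end{equation}
Let $\ell\notin S$ and $\cL(\chi)\neq0$. If $v_\ell(\cL(\chi'))\ge v$ for all $\chi'\in\chi U^\perp$, then \eqref{trace} gives $\mathrm N\mathfrak a(\chi,t)\ge\ell^v$. Proposition \ref{ideal} therefore shows that
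\begin{equation}\label{minimum}
\min_jv_\ell\big(\cL(\chi^{1+tj})\big)\ll\frac{t\log t}{\log\ell}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Let $K_0=K_f(\mu_{t_0})$ and $n=[K_0:\Q]!$. The image of the decomposition group of $v_\ell$ in $\mathrm{Gal}(\bar\Q/K_0)$ under the cyclotomic character is a closed subgroup of $\Z_S^\times$ which contains $\ell^{wn}$. Now $\ell^w$ is congruent to $1$ modulo each $p\in S$, and modulo $8$ if $2\in S$. By the Chinese remainder theorem, the closure of the group generated by $\ell^{wn}$ is $1+nt_\ell\Z_S$.

Take $t=nt_0t_\ell$. Every value of $\chi$ is the product of an element of $\mu_{t_0}$ and a root of unity whose order has its prime factors in $S$. So for each $j$, some element of the decomposition group fixes $K_f$ and carries $\chi$ to $\chi^{1+tj}$. It carries $\cL(\chi)$ to $\cL(\chi^{1+tj})$. All the valuations in \eqref{minimum} are therefore equal, and the theorem follows.
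\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $\ell\notin S$, the number $\cL(\chi)$ lies in an extension of $K_0$ unramified at $\ell$. If its valuation is positive, it is thus at least $1/[K_0:\Q]$. By Theorem \ref{A}, a prime $\sqrt x<\ell\le x$ counted in (a) then has $t_\ell\ge Y$, where $Y\asymp\log x/\log\log x$.

It follows that $\ell^w\equiv1\pmod m$ for some $m\asymp Y$ whose prime factors lie in $S$. There are $O((\log Y)^{|S|})$ such $m$, and each allows $O(1)$ residue classes. By the Brun--Titchmarsh inequality the number of such $\ell$ is
\[
\ll\frac{x(\log Y)^{|S|}}{Y\log x}\ll\frac{x}{(\log x)^{2-\epsilon}}.
\]

For (b), take $t=t_0$ in \eqref{minimum}. For large $\ell$ the right side is less than $1/[K_0:\Q]$, so some $\chi'=\chi^{1+t_0j}$ has $v_\ell(\cL(\chi'))=0$. By the proof of Theorem \ref{A}, the same holds for all the characters $(\chi')^{1+nt_0t_\ell j}$. These form a proportion at least $1/(nt_\ell)$ of the characters $\chi^{1+t_0j}$.
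\end{proof}

\end{document}
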